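\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\BB}{\mathbb B}
\newcommand{\nn}{\mathbf n}
\newcommand{\dx}{\,dx}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title{Regularity of minima with arbitrary potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a local minimiser of
$$
w\mapsto\int_\Omega\big[|Dw|^p+W(w)\big]\dx,\qquad \Omega\subset\R^n,\quad p>1,
$$
where $W\geq0$ is any Borel function. In every dimension, $(p-1)|Du|^p-W(u)$ is locally bounded above and $u$ is H\"older continuous with the optimal exponent $1-1/p$. Both bounds depend only on the energy, and they also hold for smooth critical points. They extend to isotropic integrands that are merely measurable in $u$. As a consequence, for nonnegative isotropic integrands the criterion $\mu\in L(n,1)$ for gradient continuity needs no growth condition in $u$.
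\end{abstract}

\maketitle

\section{Introduction}
This paper extends to all dimensions two facts about the functional
\begin{equation}\label{model}
w\mapsto\int_\Omega\big[|Dw|^p+W(w)\big]\dx,\qquad W\geq0,\quad p>1,
\end{equation}
that are elementary when $\Omega$ is an interval. The first is conservation of energy: the Hamiltonian $(p-1)|u'|^p-W(u)$ is constant along an extremal. This principle underlies the Lipschitz regularity theory for one-dimensional autonomous integrals, in which the integrand need only be a Borel function \cite{CV,AAB,DF}. The second is the embedding $W^{1,p}\subset C^{0,1-1/p}$. Neither fact depends on the size or the shape of $W$.

When $\Omega\subset\R^n$ with $n\geq2$, the available theory looks quite different. The H\"older continuity results originating in \cite{GG1} require $W$ to grow at most like the Sobolev power $|t|^{p^*}$; see \cite[Chapter 7]{G}. Gradient estimates for non-differentiable functionals require, in addition, H\"older continuity of the integrand in $u$ \cite{GG2,DFM}. This is also the setting of Baroni, Kuusi and Mingione \cite{BKM}, who proved that minimisers of $\int[f(x,w,Dw)+w\mu]\dx$ have a continuous gradient if $\mu$ belongs to the Lorentz space $L(n,1)$.

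Outside this framework the results concern particular classes of potentials. Lipschitz bounds are known for step functions and their monotone regularisations \cite{ACF,Caf,DK,FL}, and optimal H\"older bounds for negative powers \cite{DS1,DS2}. Modica's inequality \cite{Mod1,CGS,CFV} allows general smooth $W\geq0$, but it concerns bounded entire solutions. Its local versions \cite{HT,CDL} are proved for bounded solutions and double-well potentials, with constants depending on $W$.

We shall prove that, for every Borel function $W\colon\R\to[0,\infty]$, local minimisers of \eqref{model} satisfy
\begin{equation}\label{model1}
(p-1)|Du|^p\leq W(u)+c\fint_{B_R}|Du|^p\dx\qquad\text{a.e. in }B_{R/2}
\end{equation}
and
\begin{equation}\label{model2}
[u]_{C^{0,1-1/p}(B_{R/2})}^p\leq \frac{c}{R^{n-1}}\int_{B_R}\big[|Du|^p+W(u)\big]\dx
\end{equation}
whenever $B_R\Subset\Omega$. The constant $c$ depends only on $n$ and $p$.

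The gradient part of the integrand may also depend on $u$ in a measurable way. Given $p>1$ and $0<\nu\leq1\leq L$, we call an integrand \emph{admissible} if it has the form
\[
f(t,s)=\Phi(t,s)+W(t),\qquad \Phi(t,s)=\int_0^s\sigma(t,r)\,dr,
\]
where $W\colon\R\to[0,\infty]$ and $\sigma\colon\R\times(0,\infty)\to(0,\infty)$ are Borel functions and, for every $t\in\R$,
\begin{equation}\label{ass}
\begin{cases}
s\mapsto\sigma(t,s)/s^\nu\quad\text{is non-decreasing}\\
s\mapsto\sigma(t,s)/s^L\quad\text{is non-increasing}\\
\Phi(t,s)\geq\nu s^p-1\quad\text{for all }s\geq0.
\end{cases}
\end{equation}
The first two lines are the uniform ellipticity conditions of \cite{Lie}, imposed separately for each $t$. There is no upper bound on $f$, and nothing relates its values at different $t$. Examples are $\Phi(t,s)=s^{p(t)}$, with $p(\cdot)\geq p$ bounded and Borel, and $\Phi(t,s)=s^p+a(t)s^m$, with any $m>1$ and any Borel function $a\geq0$. We set
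\[
h(t,s):=s\sigma(t,s)-\Phi(t,s),
\]
so that $h-W$ is the Hamiltonian of $f$. For \eqref{model} we have $h=(p-1)s^p$.

Throughout, $\Omega\subset\R^n$ is open and $n\geq2$. A \emph{local minimiser} of an integral functional $\F$ is a function $u\in W^{1,p}_\loc(\Omega)$ such that, for every ball $B\Subset\Omega$, the number $\F(u,B)$ is finite and
\[
\F(u,B)\leq\F(w,B)\qquad\text{for all }w\in u+W^{1,p}_0(B).
\]
By $N$ we denote a norm on $\R^n$ that is smooth, with $D^2(N^2)$ positive definite, away from the origin.

\begin{Theorem}\label{T1}
Let $f$ be admissible and let $u$ be a local minimiser of $w\mapsto\int_\Omega f(w,N(Dw))\dx$. Then, for every ball $B_R\Subset\Omega$,
\begin{equation}\label{est1}
h(u,N(Du))\leq W(u)+c\fint_{B_R}\Phi(u,N(Du))\dx\qquad\text{a.e. in }B_{R/2},
\end{equation}
where $c$ depends only on $n,p,\nu,L,N$.
\end{Theorem}

For the H\"older estimate we use the Euclidean norm, and we allow coefficients and a forcing term:
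\begin{equation}\label{F}
\F(w,\Omega):=\int_\Omega f(x,w,|Dw|)\dx+\int_\Omega w\mu\dx.
\end{equation}
Here $f$ is a Borel function such that, for all $x,y\in\Omega$, $t\in\R$ and $s\geq0$,
\begin{equation}\label{assx}
\begin{cases}
f(x,\cdot,\cdot)\ \text{is admissible, with parameters }p,\nu,L\\
1+f(x,t,s)\leq\big[1+\omega(|x-y|)\big]\big[1+f(y,t,s)\big].
\end{cases}
\end{equation}
The modulus $\omega\colon[0,\infty)\to[0,\infty)$ is continuous and concave, with $\omega(0)=0$.

\begin{Theorem}\label{T2}
Let $u$ be a local minimiser of \eqref{F} under \eqref{assx}, and let $\mu\in L^q(\Omega)$ with $np/(2p-1)<q<\infty$. Then $u\in C^{0,\gamma}_\loc(\Omega)$ for every $\gamma\in(0,1-1/p)$. The value $\gamma=1-1/p$ is also allowed if
\begin{equation}\label{dini}
\int_0^1[\omega(\rho)]^{1/(2n+3)}\,\frac{d\rho}{\rho}<\infty.
\end{equation}
In both cases, for $B_R\Subset\Omega$ with $R\leq1$,
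\begin{equation}\label{est2}
R^{\gamma-1}[u]_{C^{0,\gamma}(B_{R/2})}\leq c\left(\fint_{B_R}\big[1+f(x,u,|Du|)\big]\dx\right)^{\frac1p}
+c\left(R^q\fint_{B_R}|\mu|^q\dx\right)^{\frac1{q(p-1)}},
\end{equation}
where $c$ depends only on $n,p,q,\nu,L,\gamma,\omega(\cdot)$.
\end{Theorem}

The exponent $1-1/p$ and the coefficient of $W(u)$ in \eqref{est1} are optimal. Indeed, every increasing $W^{1,p}_\loc$ homeomorphism of the line, viewed as a function of $x_n$, minimises \eqref{model} for a suitable $W$. The threshold for $q$ cannot be lowered either; see Section \ref{sharp}. We make no claim of optimality for the power in \eqref{dini}.

For autonomous functionals and the Euclidean norm, the two theorems can be combined. If $W$ is locally bounded, minimisers are locally Lipschitz, however fast $W$ grows or oscillates. If $W(t)\leq C(1+|t|^{-\alpha})$ for $t\neq0$ and some $\alpha>0$, then $|u|^{\alpha/p}u$ is locally Lipschitz, and so $u\in C^{0,p/(p+\alpha)}_\loc$. This is the optimal regularity found in \cite{DS1} for $p=2$, $u\geq0$ and pure powers.

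Next comes gradient continuity. Recall that $\mu\in L(n,1)$ means $\int_0^\infty|\{|\mu|>t\}|^{1/n}\,dt<\infty$. We impose the structure conditions of \cite{BKM} only on bounded ranges of $u$. Writing $F(x,t,\xi):=f(x,t,|\xi|)$, we assume that $F$ is $C^2$ in $\xi$ and that for each $M>0$ there are $L_M\geq1$ and $\alpha_M\in(0,1]$ such that
\begin{equation}\label{assM}
\begin{cases}
F(x,t,\xi)\leq L_M(1+|\xi|)^p\\
L_M^{-1}(1+|\xi|)^{p-2}I\leq\partial^2_\xi F(x,t,\xi)\leq L_M(1+|\xi|)^{p-2}I\\
|F(x,t,\xi)-F(x,t',\xi)|\leq L_M|t-t'|^{\alpha_M}(1+|\xi|)^p
\end{cases}
\end{equation}
for $|t|,|t'|\leq M$. The dependence on $M$ is unrestricted.

\begin{Theorem}\label{T3}
Let $u$ be a local minimiser of \eqref{F} under \eqref{assx} and \eqref{assM}. If $\mu\in L(n,1)$ and $\int_0^1[\omega(\rho)]^{1/2}\,d\rho/\rho<\infty$, then $Du$ is continuous.
\end{Theorem}

This applies to $f=a(x)(1+s^2)^{p/2}+b(x)W(t)$ with any locally H\"older continuous $W\geq0$, provided $a,b\geq1$ have a modulus of continuity as in the statement. The new ingredient is the local boundedness given by Theorem \ref{T2}; the final step is the theorem of \cite{BKM}.

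Minimality is needed above only because no equation is available. When there is one, the estimates hold for all its solutions.

\begin{Theorem}\label{T4}
Let $0\leq W\in C^\infty(\R)$ and let $u\in C^1(\Omega)$ be a weak solution of $p\divo(|Du|^{p-2}Du)=W'(u)$. Then \eqref{model1} and \eqref{model2} hold, with $c$ depending only on $n$ and $p$.
\end{Theorem}

H\"older estimates with constants independent of the nonlinearity are known for stable solutions when $n\leq9$ \cite{CFRS}. In Theorem \ref{T4} the sign of $W$ takes the place of stability, the energy appears on the right-hand side, and the dimension is arbitrary.

We now describe the proofs and their background. Like \cite{Mod1,CGS,CFV}, they start from a differential inequality for the Hamiltonian $P=h-W$. A function of this type has recently been used for the two-phase $(p,q)$ transmission problem in \cite{Tr}. We derive the inequality from a classical identity for level sets, in the spirit of \cite{SZ,Stern}. Its coefficients have size $1/h$. Where $W$ is large they degenerate at a rate that $P$ does not control, and so the De Giorgi--Moser theory does not apply. This is the main difficulty, and we overcome it in two ways.

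For Theorem \ref{T1} we observe that, where $P\approx1$, the weight is essentially constant \emph{on each level set of $u$}. We can therefore iterate with the Michael--Simon inequality on the level sets, a tool introduced for stable solutions by Cabr\'e \cite{Cabre}. For Theorem \ref{T2} we show that $(n-1)$-dimensional growth of the energy gives high integrability of $P_+$, which gives back the growth of the energy through Modica's monotonicity identity \cite{Mod2}. The Meyers--Ziemer inequality enters here, as it does in the theory of phase transitions \cite{Ton}. Finally, both estimates are transferred to a given minimiser by comparing it with minimisers of smooth penalised functionals.

\section{Preliminary material}

\subsection{Notation}
Unless stated otherwise, $c\geq1$ is a constant depending only on $n,p,\nu,L,N$, and $a\approx b$ means $a/c\leq b\leq ca$. We write $p'=p/(p-1)$. After decreasing $\nu$ and increasing $L$, we assume $\nu\leq p-1\leq L$. Integrating \eqref{ass}$_{1,2}$ gives
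\begin{equation}\label{comp}
\nu\Phi\leq h\leq L\Phi,\qquad h\leq s\sigma\leq ch,\qquad \Phi(t,\lambda s)\geq\lambda^{1+\nu}\Phi(t,s)\quad\text{for }\lambda\geq1.
\end{equation}
With $\sigma(t,0):=0$, both $\sigma(t,\cdot)$ and $h(t,\cdot)$ are increasing homeomorphisms of $[0,\infty)$.

Two standard properties of a Sobolev function $w$ will be used. First, $Dw=0$ a.e.\ on $w^{-1}(E)$ if $E\subset\R$ is a null set. Second, $D\Gamma(w)=d(w)Dw$ if $\Gamma$ is a primitive of a bounded Borel function $d$.

\subsection{Three classical results}
The first follows from the Michael--Simon inequality \cite{MS} and H\"older's inequality. For $n=2$ it is elementary, because a closed curve has total curvature at least $2\pi$.

\begin{Lemma}\label{MS}
Let $\Sigma\subset\R^n$ be a smooth hypersurface with second fundamental form $A$, and let $\varphi\geq0$ be Lipschitz with compact support in $\Sigma$. For every Borel set $E\subset\Sigma$,
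\[
\int_E\varphi\,d\HH\leq c(n)\big[\HH(E)\big]^{\frac1{n-1}}\int_\Sigma\big(|\nabla_\Sigma\varphi|+|A|\varphi\big)\,d\HH.
\]
\end{Lemma}

\begin{Lemma}[\cite{MZ}]\label{MZ}
Let $\mathfrak m$ be a nonnegative measure on $\R^n$ with $\mathfrak m(B_\rho(y))\leq K\rho^{n-1}$ for all balls. Then $\int|\psi|\,d\mathfrak m\leq c(n)K\int|D\psi|\dx$ for every compactly supported Lipschitz function $\psi$.
\end{Lemma}

\begin{Lemma}[\cite{DBD}]\label{DBD}
Let $\Psi\colon\R\times\R^n\to[0,\infty)$ be Borel, convex in the second variable, and such that $\Psi(\cdot,0)=0$. Then $w\mapsto\int_B\Psi(w,Dw)\dx$ is lower semicontinuous on $W^{1,1}(B)$ with respect to convergence in $L^1(B)$.
\end{Lemma}

\subsection{Regular solutions}
An admissible integrand is called \emph{smooth} if $W\in C^\infty(\R)$, $\Phi\in C^\infty(\R\times(0,\infty))$, and $(t,\xi)\mapsto\Phi(t,N(\xi))$ is of class $C^1$ on $\R\times\R^n$. Let $f$ be such an integrand, let $g(x,t)\geq0$ be smooth and let $b(x)$ be continuous. A \emph{regular solution} is a weak solution $v\in C^1$, smooth on $\{Dv\neq0\}$, of
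\begin{equation}\label{eq}
\divo\big(\sigma(v,s)\,\nn\big)=f_t(v,s)+g_t(x,v)+b,\qquad s:=N(Dv),\quad\nn:=DN(Dv).
\end{equation}
Subscripts $t,s$ denote partial derivatives. For $r,M>0$, equation \eqref{eq} and conditions \eqref{ass}$_{1,2}$ are preserved by the scaling
\begin{equation}\label{scal}
\begin{gathered}
\tilde v(x)=\frac{v(y+rx)}r,\qquad \tilde f(t,s)=\frac{f(rt,s)}M,\\
\tilde g(x,t)=\frac{g(y+rx,rt)}M,\qquad\tilde b(x)=\frac{rb(y+rx)}M.
\end{gathered}
\end{equation}
Condition \eqref{ass}$_3$ will play no role in the estimates for regular solutions.

\subsection{Approximation of the integrand}
\begin{Lemma}\label{approx}
Let $f=\Phi+W$ be admissible, let $B$ be a ball, and let $u\in W^{1,p}(B)$ satisfy $f(u,N(Du))\in L^1(B)$. There are smooth admissible integrands $\Phi_j(t,s)=\int_0^s\sigma_j(t,r)\,dr$, with the same $p$ and with the other parameters depending only on $p,\nu,L$, such that:
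\begin{itemize}
\item[(a)] for a.e.\ $t$, $\sigma_j(t,\cdot)\to\sigma(t,\cdot)$ locally uniformly in $[0,\infty)$;
\item[(b)] $\Phi_j(u,N(Du))\to\Phi(u,N(Du))$ in $L^1(B)$.
\end{itemize}
For each $\eps>0$ there is a non-decreasing sequence $0\leq W_j\in C_c^\infty(\R)$, with limit $\overline W$, such that:
\begin{itemize}
\item[(c)] $\overline W\geq W$ and $\int_B\overline W(u)\dx\leq\int_BW(u)\dx+\eps$;
\item[(d)] if $v_j\rightharpoonup v$ in $W^{1,p}(B)$ along a subsequence, then along it
\[
\int_Bf(v,N(Dv))\dx\leq\liminf_j\int_B\big[\Phi_j(v_j,N(Dv_j))+W_j(v_j)\big]\dx;
\]
\item[(e)] if $\lambda\geq1$, $0<a\in C^\infty(\overline B)$, and $g\geq0$ is smooth and bounded with bounded derivatives, then
\[
w\mapsto\int_B\big\{a(x)\big[\lambda\Phi_j(w,N(Dw))+W_j(w)\big]+g(x,w)\big\}\dx
\]
has a minimiser in $u+W^{1,p}_0(B)$. It belongs to $C^1(B)$, solves the Euler--Lagrange equation, and is smooth where its gradient does not vanish.
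\end{itemize}
\end{Lemma}

\begin{proof}
Put $\sigma^{j}:=\min\{\sigma,js^{p-1}\}$. With $\varrho$ a standard mollifier supported in $[-1,1]$ and $\delta\in(0,1)$, define
\[
\sigma_{j,\delta}(t,s):=\frac sr\iint\sigma^{j}(t-\delta y,re^{-\delta z})\varrho(y)\varrho(z)\,dy\,dz,\qquad r:=\sqrt{\delta^2+s^2}.
\]
Conditions \eqref{ass}$_{1,2}$ are preserved by minima and by averages. They also hold for $\sigma_{j,\delta}$, since $\partial\log\sigma_{j,\delta}/\partial\log s$ is a convex combination of $1$ and a number in $[\nu,L]$. Moreover $\sigma\geq\Phi/s\geq\nu s^{p-1}/2$ for $s^p\geq2/\nu$. Hence $\sigma_{j,\delta}\geq s^{p-1}/c$ for $s\geq c$, and \eqref{ass}$_3$ holds with a smaller $\nu$.

Fix $j$, and let $t$ be a Lebesgue point of $\sigma^j(\cdot,s)$ for all rational $s$. As $\delta\to0$, the functions $\sigma_{j,\delta}(t,\cdot)$ converge to $\sigma^j(t,\cdot)$ on the rationals, and therefore locally uniformly, by monotonicity. They are bounded by $cj(1+s)^{p-1}$. We can thus choose $\sigma_j:=\sigma_{j,\delta_j}$ so that
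\[
\Big|\Big\{t\in[-j,j]:\sup_{0\leq s\leq j}|\sigma_j-\sigma^j|(t,s)>1/j\Big\}\Big|\leq2^{-j}
\]
and, by dominated convergence,
\[
\int_B\int_0^{N(Du)}|\sigma_j-\sigma^j|(u,r)\,dr\dx\leq1/j.
\]
Since $\sigma^j\uparrow\sigma$, properties (a) and (b) follow.

Write $W=\sum_ic_i1_{E_i}$ with $c_i>0$ and $E_i$ Borel. Choose open sets $V_i\supset E_i$ with $c_i|\{x\in B:u(x)\in V_i\setminus E_i\}|\leq2^{-i}\eps$. Then $\overline W:=\sum_ic_i1_{V_i}$ satisfies (c), and it is the increasing limit of nonnegative functions $W_j\in C_c^\infty(\R)$.

We turn to (d). For each $i$ we have $\liminf_j\int W_j(v_j)\geq\int W_i(v)$, and so $\liminf_j\int W_j(v_j)\geq\int W(v)$. By (a) and Egorov's theorem there are increasing compact sets $K_i\subset\R$, whose union has full measure, such that $\sigma_j\to\sigma$ uniformly on $K_i\times[0,i]$. Set
\[
\Psi_i(t,s):=1_{K_i}(t)\int_0^s\sigma(t,\min\{r,i\})\,dr.
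\]
For fixed $i$ we have $\Phi_j\geq\Psi_i-\eps_js$ with $\eps_j\to0$. Lemma \ref{DBD} gives
\[
\liminf_j\int_B\Phi_j(v_j,N(Dv_j))\dx\geq\int_B\Psi_i(v,N(Dv))\dx.
\]
Since $\Psi_i(v,N(Dv))\uparrow\Phi(v,N(Dv))$ a.e., (d) follows.

Finally, with constants depending on $j$, both $\sigma_j/s$ and $\partial_s\sigma_j$ are comparable to $(1+s)^{p-2}$, and $|\partial_t\sigma_j|\leq C(1+s)^{p-2}s$. The functional in (e) therefore has standard non-degenerate $p$-growth. A minimiser exists by the direct method and is locally bounded \cite[Chapter 7]{G}. It solves the Euler--Lagrange equation and is $C^{1,\alpha}_\loc$ by \cite{Tol}. Schauder theory gives smoothness where the gradient is non-zero.
\end{proof}

\section{Proof of Theorems \ref{T1}--\ref{T4}: beginning}\label{begin}
In this section $v$ is a regular solution of \eqref{eq}, and $f,h,\sigma$ are evaluated at $(v,s)$. Define
\[
P:=h-W(v)-g(x,v).
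\]
This function is continuous. The sign of the potential enters through the inequality
\begin{equation}\label{Ph}
P\leq h.
\end{equation}
In particular $Dv\neq0$ on the open set $\{P>0\}$. There $P$ is smooth, and so are the level sets
\[
\Sigma_t:=\{v=t\}\cap\{P>0\}.
\]
Let $A$ denote their second fundamental form, and put
\[
H:=\divo\nn,\qquad Z:=DP+(D_xg)(x,v)-b\,Dv.
\]

\subsection{A differential inequality for the Hamiltonian}
No derivative of the integrand with respect to $t$ appears in the next statement.

\begin{Lemma}\label{diff}
On $\{P>0\}$ there is a smooth symmetric matrix field $\BB\approx I/h$ such that
\begin{equation}\label{key}
\divo(\BB Z)\geq\frac{|A|^2}c-\Big(1-\frac1n\Big)\frac{\langle\BB Z,Z\rangle}{P},\qquad |H|\leq\frac{c|Z|}h.
\end{equation}
\end{Lemma}

\begin{proof}
Let $G:=D^2N(Dv)$. By homogeneity, $G\,Dv=0$ and $\langle\nn,Dv\rangle=s$. The assumptions on $N$ give $sG+\nn\otimes\nn\approx I$ and $sG\approx\Pi$, where $\Pi$ is the orthogonal projection onto $(Dv)^\perp$.

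Differentiating $P=s\sigma-f-g$ and using \eqref{eq}, we find
\[
Z=sD\sigma-(f_t+g_t+b)Dv=sD\sigma-\big(\sigma H+\langle\nn,D\sigma\rangle\big)Dv,
\]
where $D\sigma=\sigma_sDs+\sigma_tDv$. Thus $Z$ is smooth and
\begin{equation}\label{Zparts}
\langle\nn,Z\rangle=-s\sigma H,\qquad GZ=s\sigma_s\,G\,Ds.
\end{equation}
The bound for $H$ follows. Define
\[
\BB:=\frac{sG}{s^2\sigma_s}+\frac{\nn\otimes\nn}{s\sigma}.
\]
Since $\nu\sigma\leq s\sigma_s\leq L\sigma$, \eqref{comp} gives $\BB\approx I/h$. We have $D\nn=G\,D^2v$ and $Ds=D^2v\,\nn$, so \eqref{Zparts} yields $\BB Z=(D\nn)\nn-H\nn$. Taking the divergence,
\[
\divo(\BB Z)=\tr\big[(D\nn)^2\big]-H^2=|S|^2-H^2,\qquad S:=G^{1/2}D^2v\,G^{1/2}.
\]
The symmetric matrix $S$ has trace $H$ and rank at most $n-1$. Hence $H^2\leq(n-1)|S|^2$, and
\[
|S|^2-H^2\geq\frac{|S|^2}n-\Big(1-\frac1n\Big)H^2.
\]
Now $|S|\approx|\Pi D^2v\,\Pi|/|Dv|=|A|$. By \eqref{Zparts}, \eqref{comp} and \eqref{Ph},
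\[
H^2=\frac{\langle\nn,Z\rangle^2}{(s\sigma)^2}\leq\frac{\langle\BB Z,Z\rangle}{s\sigma}\leq\frac{\langle\BB Z,Z\rangle}P.
\]
This proves \eqref{key}.
\end{proof}

\subsection{An energy inequality}
\begin{Lemma}\label{cacc}
Let $\varphi\geq0$ be Lipschitz with compact support in $\{P>0\}$. Suppose that, a.e.\ in $\{P>0\}$,
\[
D\varphi=\chi(Z+\zeta)\qquad\text{and}\qquad\varphi\leq\chi P,
\]
where $\zeta$ is a measurable vector field and $\chi\geq0$ is bounded, measurable and vanishes outside the support of $\varphi$. Then
\[
\int\frac{\chi|Z|^2}h\dx+\int|A|^2\varphi\dx\leq c\int\frac{\chi|\zeta|^2}h\dx.
\]
\end{Lemma}

\begin{proof}
Multiply \eqref{key} by $\varphi$, integrate by parts and use $\varphi/P\leq\chi$. This gives
\[
\frac1n\int\chi\langle\BB Z,Z\rangle\dx+\frac1c\int|A|^2\varphi\dx\leq-\int\chi\langle\BB Z,\zeta\rangle\dx.
\]
Young's inequality and $\BB\approx I/h$ complete the proof.
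\end{proof}

\section{Proof of Theorem \ref{T1}: gradient bounds}

\subsection{An iteration on the level sets}
\begin{Proposition}\label{sup}
Let $v$ be a regular solution of \eqref{eq} in $B_R$, with $b=0$. Then
\begin{equation}\label{supest}
\sup_{B_{R/2}}P\leq c\fint_{B_R}h\dx+c\sup_{B_R\times\R}\big(g+R|D_xg|\big).
\end{equation}
\end{Proposition}

\begin{proof}
By exhausting $B_R$ with smaller balls, we may assume that $v$ is a regular solution in a neighbourhood of $\overline B_R$. In Steps 1--3 we treat the normalised situation
\begin{equation}\label{norm}
B_R=B_1(0),\qquad P(0)=1,\qquad P\leq2\ \text{ in }B_1,\qquad g+|D_xg|\leq1,
\end{equation}
and we show that
\begin{equation}\label{lower}
\mathcal E:=\int_{B_1}h\dx\geq\frac1c.
\end{equation}
For this purpose we may suppose $\mathcal E\leq1$.

\emph{Step 1: Energy estimate.} Put $U:=P-2|x|^2$. For $1/4\leq k\leq1/2$ let
\[
\Omega_k:=\{x\in B_1:U(x)>k\},\qquad\varphi:=(U-k)_+,\qquad Y(k):=\int_{\Omega_k}\frac{dx}h.
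\]
Then $\Omega_k\Subset B_1\cap\{P>0\}$ and $\varphi\leq P\leq h$ on $\Omega_k$. Apply Lemma \ref{cacc} with $\chi=1_{\Omega_k}$ and $\zeta=-D_xg-4x$. Since $|\zeta|\leq5$ and $DU=Z+\zeta$, we obtain
\begin{equation}\label{energy}
\int_{\Omega_k}\frac{|Z|^2+|DU|^2+|A|^2\varphi^2}h\dx\leq cY(k).
\end{equation}

\emph{Step 2: Area of the level sets.} For any $t\in\R$, apply the divergence theorem to $\varphi\nn$ on $\{v<t\}$. Since $\langle\nn,Dv\rangle\approx|Dv|$, and $\varphi|H|\leq c|Z|$ by \eqref{key}, we get
\[
\int_{\Sigma_t}\varphi\,d\HH\leq c\int_{\Omega_k}\big(|DU|+|Z|\big)\dx\leq c\,\mathcal E^{1/2}[Y(k)]^{1/2}.
\]
The last step uses the Cauchy--Schwarz inequality and \eqref{energy}. Hence, for $k<l\leq1/2$,
\begin{equation}\label{area}
\mathcal A(l):=\sup_{t\in\R}\HH(\Sigma_t\cap\Omega_l)\leq\frac{c[Y(k)]^{1/2}}{l-k}.
\end{equation}

\emph{Step 3: Iteration.} On $\Sigma_t\cap\Omega_{1/4}$, \eqref{norm} gives $W(t)+1/4\leq h\leq W(t)+3$. Define $s_*(t)$ by $h(t,s_*(t))=1+W(t)$. By \eqref{comp}, $|Dv|\approx s_*(t)$ on this set. Therefore
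\begin{equation}\label{weight}
\frac1{h|Dv|}\approx\lambda(t):=\frac1{[1+W(t)]\,s_*(t)}\qquad\text{on }\Sigma_t\cap\Omega_{1/4}.
\end{equation}
Lemma \ref{MS} gives, for every $t$,
\[
(l-k)\HH(\Sigma_t\cap\Omega_l)\leq c[\mathcal A(l)]^{\frac1{n-1}}\int_{\Sigma_t\cap\Omega_k}\big(|DU|+|A|\varphi\big)\,d\HH.
\]
Multiply by $\lambda(t)$ and integrate in $t$. By the coarea formula, \eqref{weight}, the Cauchy--Schwarz inequality and \eqref{energy},
\[
(l-k)Y(l)\leq c[\mathcal A(l)]^{\frac1{n-1}}\int_{\Omega_k}\frac{|DU|+|A|\varphi}h\dx\leq c[\mathcal A(l)]^{\frac1{n-1}}Y(k).
\]
Together with \eqref{area} this gives
\[
Y(l)\leq c(l-k)^{-\frac n{n-1}}[Y(k)]^{1+\delta},\qquad\delta:=\frac1{2(n-1)}.
\]
With $k_i:=1/2-2^{-i-2}$, $i\geq0$, we obtain $Y(k_{i+1})\leq c4^i[Y(k_i)]^{1+\delta}$. Moreover $Y(k_0)\leq16\mathcal E$, because $h>1/4$ on $\Omega_{1/4}$. If $\mathcal E$ were smaller than a constant $1/c$, the standard iteration lemma \cite[Lemma 7.1]{G} would give $Y(1/2)=0$. This is impossible, since $U$ is continuous and $U(0)=1$. So \eqref{lower} holds.

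\emph{Step 4: Scaling.} Let $d(x)$ be the distance from $x$ to $\partial B_R$. We may assume that $d^nP$ has a positive maximum in $\overline B_R$, attained at $y$. Put $M:=P(y)$ and $r:=(1-2^{-1/n})d(y)$. Then $P\leq2M$ in $B_r(y)$. Either $M\leq\sup(g+R|D_xg|)$, or the scaling \eqref{scal} produces \eqref{norm}. In the second case \eqref{lower} reads $Mr^n\leq c\int_{B_r(y)}h\dx$. Since $(R/2)^nP\leq[d(y)]^nM$ in $B_{R/2}$, \eqref{supest} follows in both cases.
\end{proof}

\subsection{Selection of the minimiser}
Let $u$ be as in Theorem \ref{T1}, and write
\[
B:=B_R,\qquad\F(w):=\int_Bf(w,N(Dw))\dx,\qquad J:=\int_B\Phi(u,N(Du))\dx.
\]
The functional $\F$ may have many minimisers and need not be lower semicontinuous. We therefore use a penalisation to select $u$.

Fix $\eps\in(0,1)$ and put $\vartheta(t):=t^2/(1+t^2)$. Choose $\bar u\in C_c^\infty(\R^n)$ with $\int_B\vartheta(u-\bar u)\dx\leq\eps^2$. Then choose $\kappa\in(0,1)$ so small that
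\[
g(x,t):=\kappa\,\vartheta(t-\bar u(x))\qquad\text{satisfies}\qquad g+R|D_xg|\leq\eps.
\]
Apply Lemma \ref{approx} with $\kappa\eps^2$ in place of $\eps$, and let $v_j\in u+W^{1,p}_0(B)$ minimise
\[
w\mapsto\int_B\big[(1+\kappa\eps)\Phi_j(w,N(Dw))+W_j(w)+g(x,w)\big]\dx.
\]
Comparison with $u$ shows that $\{v_j\}$ is bounded in $W^{1,p}(B)$. Along a subsequence,
\[
v_j\rightharpoonup v\in u+W^{1,p}_0(B),\qquad\int_B\Phi_j(v_j,N(Dv_j))\dx\to J_1,\qquad\int_BW_j(v_j)\dx\to J_2.
\]
The same comparison, with Lemma \ref{approx}(b),(c), gives
\[
(1+\kappa\eps)J_1+J_2+\kappa\int_B\vartheta(v-\bar u)\dx\leq\F(u)+\kappa\eps J+2\kappa\eps^2.
\]
On the other hand, $J_1+J_2\geq\F(v)\geq\F(u)$ by Lemma \ref{approx}(d) and the minimality of $u$. Subtracting and dividing by $\kappa$,
\begin{equation}\label{select}
\eps J_1+\int_B\vartheta(v-\bar u)\dx\leq\eps J+2\eps^2.
\end{equation}

Now take $\eps=2^{-k}$, and denote by $\overline W_k$ the corresponding limit potential. The integrands $\Phi_j$ do not depend on $k$. By \eqref{select} we can choose $j(k)\geq k$ so that the functions $u_k:=v_{j(k)}$ satisfy
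\[
u_k\to u\ \text{ in measure},\qquad\limsup_k\int_B\Phi_{j(k)}(u_k,N(Du_k))\dx\leq J.
\]
Let $h_k:=s\sigma_{j(k)}-\Phi_{j(k)}$. Each $u_k$ is a regular solution with $b=0$. By Proposition \ref{sup} and \eqref{comp}, there is $c$ such that, for any $\Lambda>cJ/|B|$ and all large $k$,
\begin{equation}\label{estk}
h_k(u_k,N(Du_k))\leq\overline W_k(u_k)+\Lambda\qquad\text{in }B_{R/2}.
\end{equation}

\subsection{Passage to the limit}
Consider the Borel set
\[
T:=\{t\in\R:W(t)<\infty\ \text{and}\ \overline W_k(t)\to W(t)\}.
\]
Since $\sum_k\int_B[\overline W_k(u)-W(u)]\dx<\infty$, we have $u(x)\in T$ for a.e.\ $x\in B$. Define Borel functions $S_k,S\colon\R\to(0,\infty]$ by
\[
h_k(t,S_k(t))=\overline W_k(t)+\Lambda,\qquad h(t,S(t))=W(t)+\Lambda.
\]
By Lemma \ref{approx}(a) and the strict monotonicity of $h(t,\cdot)$, we have $S_k(t)\to S(t)$ for a.e.\ $t\in T$.

For $m\in\mathbb N$ put $d:=1_T\min\{1/S,m\}$ and $d_k:=\min\{d,1/S_k\}$. Let $\Gamma,\Gamma_k$ be their primitives vanishing at $0$. These are $m$-Lipschitz, and $\Gamma_k\to\Gamma$ locally uniformly. Hence $\Gamma_k(u_k)\to\Gamma(u)$ in measure. By \eqref{estk},
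\[
N\big(D\Gamma_k(u_k)\big)=d_k(u_k)N(Du_k)\leq1\qquad\text{a.e. in }B_{R/2}.
\]
This convex constraint passes to the limit, so $d(u)N(Du)\leq1$ a.e.\ in $B_{R/2}$. Letting $m\to\infty$ gives $N(Du)\leq S(u)$, that is, $h(u,N(Du))\leq W(u)+\Lambda$. Letting $\Lambda\downarrow cJ/|B|$ proves Theorem \ref{T1}. \qed

\section{Proof of Theorems \ref{T2}--\ref{T4}: H\"older estimates and gradient continuity}
From now on $N$ is the Euclidean norm.

\subsection{A monotonicity formula}
\begin{Proposition}\label{mono}
There is $\kappa_0=\kappa_0(n,\nu,L)\in(0,1)$ with the following property. Let $v$ be a regular solution of \eqref{eq} in $B_R=B_R(x_0)$, with finite energy, with $g=0$ and with $R|b||Dv|\leq\kappa_0h$. Then the function
\[
\rho\mapsto\frac1{\rho^{n-1}}\int_{B_\rho(x_0)}f(v,|Dv|)\dx+c\Big(\frac\rho R\Big)^{1/2}\frac1{R^{n-1}}\int_{B_R}f(v,|Dv|)\dx
\]
is non-decreasing on $(0,R/16)$.
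\end{Proposition}

\begin{proof}
We keep the notation of Section \ref{begin}. In Steps 1 and 2 we suppose that $v$ is a regular solution in $B_2(0)$, that $|b||Dv|\leq\kappa_0h$, and that
\begin{equation}\label{morrey}
\int_{B_\rho(z)}h\dx\leq\rho^{n-1}\qquad\text{for every ball }B_\rho(z)\subset B_2.
\end{equation}
Step 3 removes this assumption.

\emph{Step 1: Higher integrability of $P_+$.} Let $\bar h:=\max\{h,1\}$ and $Q:=\max\{P,1\}$, so that $1\leq Q\leq\bar h$. By \eqref{morrey}, Lemma \ref{MZ} applies to the measure $\bar h1_{B_1}dx$. For $\psi$ Lipschitz with compact support in $B_1$ it gives $\int\psi^2\bar h\dx\leq c\int|\psi||D\psi|\dx$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{hardy}
\int\psi^2\bar h\dx\leq c\int\frac{|D\psi|^2}{\bar h}\dx.
\end{equation}

Let $0\leq\eta\in C_c^\infty(B_1)$ and $m\in\{1,\dots,2n-1\}$. We apply Lemma \ref{cacc} with
\[
\varphi=\eta^2(Q^m-1),\qquad\chi=m\eta^2P^{m-1}1_{\{P>1\}},\qquad\zeta=b\,Dv+\frac{2(P^m-1)}{m\eta P^{m-1}}D\eta,
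\]
where $\zeta$ is defined on $\{\chi>0\}$. Since $DP=Z+b\,Dv$ and $P\leq h$, we obtain
\[
\int\frac{\eta^2Q^{m-1}|DQ|^2}{\bar h}\dx\leq c\kappa_0^2\int\eta^2Q^{m-1}\bar h\dx+c\int Q^m|D\eta|^2\dx.
\]
Using this in \eqref{hardy} with $\psi=\eta Q^{(m+1)/2}$ gives
\[
\int\eta^2Q^{m+1}\bar h\dx\leq c\kappa_0^2\int\eta^2Q^{m+1}\bar h\dx+c\int Q^m|D\eta|^2\dx.
\]
Fix $\kappa_0$ with $c\kappa_0^2\leq1/2$. Then $\int\eta^2Q^{m+1}\dx\leq c\int Q^m|D\eta|^2\dx$. We have $\int_{B_1}Q\dx\leq c$ by \eqref{morrey}, so $2n-1$ steps with nested cut-off functions yield
\begin{equation}\label{high}
\int_{B_{1/2}}Q^{2n}\dx\leq c.
\end{equation}

\emph{Step 2: Inner variations.} The function $v$ is a $C^1$ solution, and the integrand is $C^1$ and strictly convex in the gradient. By \cite{DMS}, the Pucci--Serrin identity
\[
\int\big[f\divo X-s\sigma\langle\nn,DX\,\nn\rangle\big]\dx=\int b\,\langle X,Dv\rangle\dx
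\]
therefore holds for all $X\in C^1_c(B_2,\R^n)$. Let $X$ approximate $x1_{B_\rho}$, and note that $nf-s\sigma=(n-1)f-P$. We find
\[
\frac d{d\rho}\left(\rho^{1-n}\int_{B_\rho}f\dx\right)=\rho^{1-n}\int_{\partial B_\rho}s\sigma\Big\langle\nn,\frac x\rho\Big\rangle^2d\HH-\rho^{-n}\int_{B_\rho}\big(P+b\langle x,Dv\rangle\big)\dx.
\]
For $\rho\leq1/2$, \eqref{high} gives $\rho^{-n}\int_{B_\rho}P_+\dx\leq c\rho^{-1/2}$, while \eqref{morrey} gives $\rho^{1-n}\int_{B_\rho}|b||Dv|\dx\leq1$. Hence
\begin{equation}\label{mono0}
\rho\mapsto\rho^{1-n}\int_{B_\rho}f\dx+c\rho^{1/2}\quad\text{is non-decreasing on }(0,1/2].
\end{equation}

\emph{Step 3: Absorption.} We return to the setting of the statement. By exhaustion we may assume that $v$ is a regular solution near $\overline B_R$. Let $d(y)$ be the distance from $y$ to $\partial B_R$, and define
\[
\Theta:=\sup\left\{\Big(\frac{d(y)}\rho\Big)^{n-1}\int_{B_\rho(y)}h\dx\ :\ y\in B_R,\ 0<\rho\leq\frac{d(y)}2\right\}<\infty.
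\]
If $\Theta=0$, then $v$ is constant and there is nothing to prove. Otherwise fix $y\in B_R$ and let $r:=d(y)/8$. If $B_\rho(z)\subset B_{2r}(y)$, then $d(z)\geq6r$ and $\rho\leq d(z)/2$, so that $\int_{B_\rho(z)}h\dx\leq\Theta(\rho/r)^{n-1}$. The scaling \eqref{scal} with $M=\Theta r^{-n}$ therefore produces the situation of Steps 1 and 2. By \eqref{mono0},
\begin{equation}\label{mono1}
\rho\mapsto\Big(\frac r\rho\Big)^{n-1}\int_{B_\rho(y)}f\dx+c\,\Theta\Big(\frac\rho r\Big)^{1/2}\quad\text{is non-decreasing on }(0,r/2].
\end{equation}
For $\tau\in(0,1/2)$ and $\rho\leq\tau r$ it follows that
\[
\Big(\frac r\rho\Big)^{n-1}\int_{B_\rho(y)}f\dx\leq\tau^{1-n}\int_{B_R}f\dx+c\tau^{1/2}\Theta.
\]
The same bound is trivial for $\tau r\leq\rho\leq4r$. Since $h\leq Lf$, taking the supremum over $y$ and $\rho$ gives
\[
\Theta\leq c\tau^{1-n}\int_{B_R}f\dx+c\tau^{1/2}\Theta.
\]
For small $\tau$ this yields $\Theta\leq c\int_{B_R}f\dx$. The proposition now follows from \eqref{mono1} with $y=x_0$.
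\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By standard elliptic regularity, $u$ is smooth where $Du\neq0$. It is thus a regular solution with $\Phi=s^p$ and $g=b=0$. Proposition \ref{sup} gives \eqref{model1}. For $y\in B_{R/2}$ and $\rho\leq R/2$, Proposition \ref{mono} in $B_{R/2}(y)$ gives
\[
\int_{B_\rho(y)}|Du|^p\dx\leq c\Big(\frac\rho R\Big)^{n-1}\int_{B_R}\big[|Du|^p+W(u)\big]\dx.
\]
Morrey's lemma then yields \eqref{model2}.
\end{proof}

\subsection{A comparison estimate for the energy density}
Let $u$ be as in Theorem \ref{T2}. Constants may now depend also on $q$ and $\omega(\cdot)$. Scaling as in \eqref{scal} with $M=1$, and with $\mu$ transformed like $b$, we may assume $B_R=B_1$. Since $R\leq1$, \eqref{assx} is preserved.

Fix $x_0\in B_{1/2}$. All balls $B_r,B_\rho$ below are centred at $x_0$ and have radius at most $1/2$. The frozen integrand $f_0:=1+f(x_0,\cdot,\cdot)$ is admissible, and $f_0\geq\nu s^p$. Put
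\[
e(r):=\int_{B_r}f_0(u,|Du|)\dx,\qquad K:=\|\mu\|_{L^q(B_1)}^{p'},
\]
and
\[
\tilde\omega(r):=\omega(r)+r^\beta,\qquad\beta:=\min\Big\{1,\,2-\frac1p-\frac nq\Big\}>0.
\]

Let $w\in u+W^{1,p}_0(B_r)$ satisfy $\int_{B_r}f_0(w,|Dw|)\dx\leq4e(r)$. The lower bound on $q$ implies $1/q'>1/p-1/n$. By the inequalities of H\"older, Sobolev and Young,
\[
\int_{B_r}|\mu||w-u|\dx\leq cK^{\frac1{p'}}r^{1+\frac n{q'}-\frac np}[e(r)]^{\frac1p}\leq cr^\beta\big[e(r)+Kr^{n-1}\big].
\]
The minimality of $u$ and two applications of \eqref{assx} now give
\begin{equation}\label{almost}
e(r)\leq\int_{B_r}f_0(w,|Dw|)\dx+c\,\tilde\omega(r)\big[e(r)+Kr^{n-1}\big].
\end{equation}

The frozen functional is not convex, so \eqref{almost} does not imply that $u$ is close to one of its minimisers. We compare energy distributions instead. Fix a smooth non-increasing function $\phi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and define
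\[
\theta(\rho):=\rho^{1-n}\int\phi\Big(\frac{|x-x_0|}\rho\Big)f_0(u,|Du|)\dx.
\]

\begin{Lemma}\label{transfer}
If $r\leq1/2$ and $\rho\leq r/16$, then
\[
\theta(\rho/2)\leq\theta(\rho)+c\left[\Big(\frac\rho r\Big)^{1/2}+\Big(\frac r\rho\Big)^n\tilde\omega(r)\right]\big[r^{1-n}e(r)+K\big].
\]
\end{Lemma}

\begin{proof}
Let $\psi(x):=\phi(2|x-x_0|/\rho)-2^{1-n}\phi(|x-x_0|/\rho)$. Then $|\psi|\leq1$, $|D\psi|\leq c/\rho$ and
\begin{equation}\label{difftheta}
\theta(\rho/2)-\theta(\rho)=(\rho/2)^{1-n}\int_{B_r}\psi f_0(u,|Du|)\dx.
\end{equation}
Consider the weight $a:=1-\kappa\psi$, where $\kappa:=\kappa_1\rho/r$ and $\kappa_1\in(0,1)$ is chosen below. Note that $1/2\leq a\leq3/2$.

For $0<\eps\leq e(r)/2$, apply Lemma \ref{approx} to $f_0$ and $u$ in $B_r$. Write $f_j:=\Phi_j+W_j$, and let $v_j\in u+W^{1,p}_0(B_r)$ minimise $\int_{B_r}af_j(w,|Dw|)\dx$. Then $v_j$ is a regular solution with $g=0$ and $b=-\sigma_j\langle\nn,Da\rangle/a$. Since $r|Da|/a\leq c\kappa_1$, by \eqref{comp} we can fix $\kappa_1=\kappa_1(n,p,\nu,L)$ so that Proposition \ref{mono} applies to $v_j$ in $B_r$.

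Abbreviate $e_j:=f_j(v_j,|Dv_j|)$. We have
\[
\rho^{1-n}\int\phi\Big(\frac{|x-x_0|}\rho\Big)e_j\dx=\int_{1/2}^1|\phi'(\lambda)|\lambda^{n-1}\left((\lambda\rho)^{1-n}\int_{B_{\lambda\rho}}e_j\dx\right)d\lambda,
\]
and likewise with $\rho/2$ in place of $\rho$. Proposition \ref{mono} therefore gives
\begin{equation}\label{diffj}
(\rho/2)^{1-n}\int_{B_r}\psi e_j\dx\leq c\Big(\frac\rho r\Big)^{1/2}r^{1-n}\int_{B_r}e_j\dx.
\end{equation}

By the minimality of $v_j$ and Lemma \ref{approx}(b),(c),
\begin{equation}\label{up}
\limsup_j\int_{B_r}(1-\kappa\psi)e_j\dx\leq e(r)-\kappa\int_{B_r}\psi f_0(u,|Du|)\dx+\eps.
\end{equation}
In particular $\limsup_j\int_{B_r}e_j\dx\leq4e(r)$. Pass to a subsequence along which $v_j\rightharpoonup v$ in $W^{1,p}(B_r)$ and both $\int e_j$ and $\int\psi e_j$ converge. By Lemma \ref{approx}(d) we may take $w=v$ in \eqref{almost}, and we obtain
\[
\lim_j\int_{B_r}e_j\dx\geq e(r)-c\,\tilde\omega(r)\big[e(r)+Kr^{n-1}\big].
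\]
Combining this with \eqref{up},
\[
\int_{B_r}\psi f_0(u,|Du|)\dx\leq\lim_j\int_{B_r}\psi e_j\dx+\frac{c\,\tilde\omega(r)}\kappa\big[e(r)+Kr^{n-1}\big]+\frac\eps\kappa.
\]
Insert this in \eqref{difftheta}, use \eqref{diffj}, and let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Given $\rho$, choose $r=\lambda\rho$ with $\lambda:=[\tilde\omega(\rho)]^{-2/(2n+3)}$. We have $\tilde\omega(\rho)\geq\rho$ for $\rho\leq1$, and $\tilde\omega(\rho)\to0$ as $\rho\to0$. Hence there is $\rho_0=\rho_0(n,p,q,\omega(\cdot))>0$ such that $\lambda\geq16$ and $r\leq1/8$ for $\rho\leq\rho_0$. By concavity, $\tilde\omega(r)\leq\lambda\tilde\omega(\rho)$. Thus
\[
\Big(\frac\rho r\Big)^{1/2}+\Big(\frac r\rho\Big)^n\tilde\omega(r)\leq\lambda^{-1/2}+\lambda^{n+1}\tilde\omega(\rho)=2[\tilde\omega(\rho)]^{1/(2n+3)}.
\]

Let $M_i:=K+\max_{1\leq l\leq i}\theta(2^{-l})$ and take $\rho=2^{-i}\leq\rho_0$. There is $l\in\{1,\dots,i\}$ with $2r\leq2^{-l}<4r$, and so $r^{1-n}e(r)\leq4^{n-1}\theta(2^{-l})\leq4^{n-1}M_i$. Lemma \ref{transfer} gives
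\[
M_{i+1}\leq\Big(1+c\big[\tilde\omega(2^{-i})\big]^{1/(2n+3)}\Big)M_i.
\]
At the first index with $2^{-i}\leq\rho_0$ we have $M_i\leq cE$, where
\[
E:=K+\int_{B_1}\big[1+f(x,u,|Du|)\big]\dx.
\]
The factors in the recursion tend to $1$. Therefore $M_i\leq c(\delta)2^{i\delta}E$ for every $\delta>0$. Under \eqref{dini} their product converges, and $\delta=0$ is allowed. It follows that
\[
\int_{B_\rho(x_0)}|Du|^p\dx\leq c(\delta)E\rho^{n-1-\delta}\qquad\text{for all }x_0\in B_{1/2}\text{ and }\rho\leq1/4.
\]
Morrey's lemma gives \eqref{est2} with $\gamma=1-(1+\delta)/p$. \qed

\medskip
To deduce \eqref{model2} for minimisers of \eqref{model}, scale to $R=1$. Then apply \eqref{est2} to $\lambda u$, which is a minimiser for the potential $\lambda^pW(\cdot/\lambda)$, and let $\lambda\to\infty$.

\subsection{Proof of Theorem \ref{T3}}
We use the following case of \cite[Theorem 1.1]{BKM}. Suppose that $\tilde F(x,t,\xi)$ is $C^2$ in $\xi$, satisfies \eqref{assM} with constants independent of $M$, and obeys
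\[
\tilde F\geq\frac{(1+|\xi|)^p}C,\qquad|\tilde F(x,t,\xi)-\tilde F(y,t,\xi)|\leq C\omega(|x-y|)(1+|\xi|)^p.
\]
If $\omega$ and $\mu$ are as in Theorem \ref{T3}, then local minimisers of
\[
\tilde\F(w):=\int\big[\tilde F(x,w,Dw)+w\mu\big]\dx
\]
have a continuous gradient.

Since $L(n,1)\subset L^n$ and $n>np/(2p-1)$, Theorem \ref{T2} shows that $u$ is continuous. Fix $\Omega'\Subset\Omega$ and let $M:=\sup_{\Omega'}|u|$. Let $\mathsf T$ be the truncation at the levels $\pm(M+1)$. By \eqref{assx} and \eqref{assM}, the integrand $\tilde F(x,t,\xi):=1+F(x,\mathsf T(t),\xi)$ has the properties listed above. It remains to check that $u$ minimises $\tilde\F$ on small balls $B_r\Subset\Omega'$.

Let $\tilde u$ minimise $\tilde\F$ in $u+W^{1,p}_0(B_r)$. For $k\geq M$ let $A_k:=\{\tilde u>k\}$, and compare $\tilde u$ with $\min\{\tilde u,k\}$. With $C$ independent of $r$ and $k$,
\[
\int_{A_k}|D\tilde u|^p\dx\leq C|A_k|+C\int_{A_k}|\mu|(\tilde u-k)\dx\leq C|A_k|+C\|\mu\|_{L^n}\int_{A_k}|D\tilde u|\dx.
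\]
Young's inequality gives $\int_{A_k}|D\tilde u|\dx\leq C|A_k|$. By Sobolev's inequality, $(l-k)|A_l|^{1-1/n}\leq C|A_k|$ for $l>k$, and the usual iteration yields $\tilde u\leq M+Cr$. In the same way, $\tilde u\geq-M-Cr$.

For small $r$ we thus have $|\tilde u|\leq M+1$, and so
\[
\tilde\F(\tilde u,B_r)=|B_r|+\F(\tilde u,B_r)\geq|B_r|+\F(u,B_r)=\tilde\F(u,B_r).
\]
Hence $u$ minimises $\tilde\F$ in $B_r$, and $Du$ is continuous there. \qed

\subsection{Optimality}\label{sharp}
Let $U\in W^{1,p}_\loc(\R)$ be an increasing homeomorphism of $\R$, and fix a finite nonnegative Borel representative of $U'$. Put
\[
u(x):=U(x_n),\qquad k:=U'\circ U^{-1},\qquad W:=(p-1)k^p,\qquad k_m:=\min\{k,m\}.
\]
For a ball $B$ and $w\in u+W^{1,p}_0(B)$, Young's inequality and the divergence theorem give
\[
\int_B\big[|Dw|^p+W(w)\big]\dx\geq p\int_B[k_m(w)]^{p-1}D_nw\dx=p\int_B[k_m(u)]^{p-1}D_nu\dx.
\]
As $m\to\infty$, the last term tends to $p\int_B|Du|^p\dx$, which is the energy of $u$. So $u$ is a local minimiser of \eqref{model}, and $(p-1)|Du|^p=W(u)$. Since $U'$ may be unbounded, the coefficient of $W(u)$ in \eqref{model1} cannot be reduced. Since $U$ need not be H\"older continuous with any exponent larger than $1-1/p$, the exponent in \eqref{model2} and in Theorem \ref{T2} is optimal.

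Next, take $W=0$ and $u=|x|^\gamma$. The corresponding datum $\mu$ is a multiple of $|x|^{(\gamma-1)(p-1)-1}$. If $q<np/(2p-1)$, it belongs to $L^q_\loc$ for some $\gamma<1-1/p$. Thus Theorem \ref{T2} fails below the stated threshold.

Finally, the sign of $W$ cannot be dispensed with in Theorem \ref{T4}, even if $W$ is replaced by $|W|$ in \eqref{model2}. For $n\geq3$, the concentrating positive solutions of $-\Delta u=u^{(n+2)/(n-2)}$ have bounded $\int(|Du|^2+u^{2n/(n-2)})\dx$ and are not equicontinuous.

\begin{thebibliography}{99}

\bibitem{ACF} H.W. Alt, L.A. Caffarelli, A. Friedman, Variational problems with two phases and their free boundaries. \emph{Trans. Amer. Math. Soc.} 282 (1984), 431--461.

\bibitem{AAB} L. Ambrosio, O. Ascenzi, G. Buttazzo, Lipschitz regularity for minimizers of integral functionals with highly discontinuous integrands. \emph{J. Math. Anal. Appl.} 142 (1989), 301--316.

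\bibitem{BKM} P. Baroni, T. Kuusi, G. Mingione, Borderline gradient continuity of minima. \emph{J. Fixed Point Theory Appl.} 15 (2014), 537--575.

\bibitem{Cabre} X. Cabr\'e, Regularity of minimizers of semilinear elliptic problems up to dimension 4. \emph{Comm. Pure Appl. Math.} 63 (2010), 1362--1380.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9. \emph{Acta Math.} 224 (2020), 187--252.

\bibitem{Caf} L.A. Caffarelli, Uniform Lipschitz regularity of a singular perturbation problem. \emph{Differential Integral Equations} 8 (1995), 1585--1590.

\bibitem{CGS} L.A. Caffarelli, N. Garofalo, F. Seg\`ala, A gradient bound for entire solutions of quasi-linear equations and its consequences. \emph{Comm. Pure Appl. Math.} 47 (1994), 1457--1473.

\bibitem{CDL} Y. Chen, W. Dai, Y. Li, Convergence of phase interfaces for quasilinear Allen--Cahn equations. arXiv:2612.01616.

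\bibitem{CV} F.H. Clarke, R.B. Vinter, Regularity properties of solutions to the basic problem in the calculus of variations. \emph{Trans. Amer. Math. Soc.} 289 (1985), 73--98.

\bibitem{CFV} M. Cozzi, A. Farina, E. Valdinoci, Gradient bounds and rigidity results for singular, degenerate, anisotropic partial differential equations. \emph{Comm. Math. Phys.} 331 (2014), 189--214.

\bibitem{DF} G. Dal Maso, H. Frankowska, Autonomous integral functionals with discontinuous nonconvex integrands: Lipschitz regularity of minimizers, DuBois-Reymond necessary conditions, and Hamilton--Jacobi equations. \emph{Appl. Math. Optim.} 48 (2003), 39--66.

\bibitem{DFM} C. De Filippis, G. Mingione, Nonuniformly elliptic Schauder theory. \emph{Invent. Math.} 234 (2023), 1109--1196.

\bibitem{DBD} E. De Giorgi, G. Buttazzo, G. Dal Maso, On the lower semicontinuity of certain integral functionals. \emph{Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur.} (8) 74 (1983), 274--282.

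\bibitem{DMS} M. Degiovanni, A. Musesti, M. Squassina, On the regularity of solutions in the Pucci--Serrin identity. \emph{Calc. Var. Partial Differential Equations} 18 (2003), 317--334.

\bibitem{DS1} D. De Silva, O. Savin, The Alt--Phillips functional for negative powers. arXiv:2203.07123.

\bibitem{DS2} D. De Silva, O. Savin, Uniform density estimates and $\Gamma$-convergence for the Alt--Phillips functional of negative powers. arXiv:2205.08436.

\bibitem{DK} S. Dipierro, A.L. Karakhanyan, Stratification of free boundary points for a two-phase variational problem. \emph{Adv. Math.} 328 (2018), 40--81.

\bibitem{FL} F. Ferrari, C. Lederman, Lipschitz regularity of solutions to two-phase $p$-Laplacian free boundary problems with right hand side. arXiv:2603.15024.

\bibitem{GG1} M. Giaquinta, E. Giusti, On the regularity of the minima of variational integrals. \emph{Acta Math.} 148 (1982), 31--46.

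\bibitem{GG2} M. Giaquinta, E. Giusti, Differentiability of minima of non-differentiable functionals. \emph{Invent. Math.} 72 (1983), 285--298.

\bibitem{G} E. Giusti, \emph{Direct methods in the calculus of variations}. World Scientific, 2003.

\bibitem{HT} J.E. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory. \emph{Calc. Var. Partial Differential Equations} 10 (2000), 49--84.

\bibitem{Lie} G.M. Lieberman, The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations. \emph{Comm. Partial Differential Equations} 16 (1991), 311--361.

\bibitem{MZ} N.G. Meyers, W.P. Ziemer, Integral inequalities of Poincar\'e and Wirtinger type for BV functions. \emph{Amer. J. Math.} 99 (1977), 1345--1360.

\bibitem{MS} J.H. Michael, L.M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.} 26 (1973), 361--379.

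\bibitem{Mod1} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations. \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.

\bibitem{Mod2} L. Modica, Monotonicity of the energy for entire solutions of semilinear elliptic equations. In: \emph{Partial differential equations and the calculus of variations, Vol. II}, Birkh\"auser, 1989, 843--850.

\bibitem{Stern} D. Stern, Scalar curvature and harmonic maps to $S^1$. \emph{J. Differential Geom.} 122 (2022), 259--269.

\bibitem{SZ} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains. \emph{Arch. Rational Mech. Anal.} 141 (1998), 375--400.

\bibitem{Tol} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations. \emph{J. Differential Equations} 51 (1984), 126--150.

\bibitem{Ton} Y. Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 4 (2005), 487--510.

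\bibitem{Tr} \emph{Regularity for free transmission problems with arbitrary phase exponents}. Preprint, arXiv:2612.42227.

\end{thebibliography}

\end{document}
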